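\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}{Remark}
\newtheorem{mydef}{Definition}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}

\title{Existence of complete cscK metrics on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Which non-compact complex manifolds carry a complete constant scalar curvature K\"ahler (cscK) metric? We prove that every Stein manifold of dimension at least two does, with negative scalar curvature, and that the metric can be found in any prescribed cohomology class. No compactification, symmetry, hyperbolicity or condition at infinity is assumed. This is a non-compact counterpart of the existence of cscK metrics on smooth minimal models. It applies to all smooth affine varieties and all domains of holomorphy of dimension at least two. The proof also shows that the Cheng-Yau metric of a strongly pseudoconvex Runge domain is a limit of complete cscK metrics on the ambient manifold.
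\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $X$ be a connected K\"ahler manifold of dimension $n \geq 2$ with canonical bundle $K_X$. When $X$ is compact, positivity of $K_X$ produces constant scalar curvature K\"ahler (cscK) metrics. This is due to Aubin \cite{Aubin} and Yau \cite{Yau} for $K_X$ ample, to Jian-Shi-Song \cite{JSS} for $K_X$ semi-ample, and to Sj\"ostr\"om Dyrefelt \cite{SD1} and Song \cite{Song} for $K_X$ nef. In the last two cases the K\"ahler class is close to the canonical class, and the limit of the metrics has recently been identified for $K_X$ semi-ample \cite{FL, JS}. Without any positivity, it was shown in \cite{SD2} that every projective manifold becomes cscK after a suitable blowup.

Stein manifolds are natural non-compact analogues of minimal models, since they contain no compact curves and $K_X$ admits a metric of positive curvature. Here one asks for \emph{complete} metrics, and much less is known. Cheng-Yau \cite{CY} and Mok-Yau \cite{MY} constructed complete negative K\"ahler-Einstein metrics on bounded pseudoconvex domains, and R. Kobayashi \cite{Kob} did so on complements of normal crossing divisors $D \subset Y$ with $K_Y + D$ ample. Such metrics force the manifold to be volume hyperbolic, so they cannot exist on all Stein manifolds. The constructions of complete non-Einstein cscK metrics that we know of use either symmetry, as in Hwang-Singer \cite{HS} and Fu-Yau-Zhou \cite{FYZ}, or a compactification with a special divisor at infinity, as in Aoi \cite{Aoi}.

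In this paper we show that on Stein manifolds there is no obstruction, either from the complex structure or from the class:

\begin{thm} \label{Thm main}
Let $X$ be a Stein manifold of dimension $n \geq 2$. Then every class in $H^2(X,\R)$ contains a complete K\"ahler metric of constant scalar curvature $-n$.
\end{thm}

\noindent By scaling, $-n$ may be replaced by any negative number. In the language of Chen-Cheng \cite{CC2}, Stein manifolds of dimension at least two are thus non-compact Calabi dream manifolds. The statement is false for $n = 1$, as $\C$ and $\C^*$ show.

The proof gives more, namely a Runge type approximation property. Call $\Omega \Subset X$ \emph{admissible} if it is a connected component of $\{\rho < 0\}$, where $\rho$ is a smooth strictly plurisubharmonic (psh) exhaustion function of $X$ having $0$ as a regular value.

\begin{cor} \label{Cor approx}
Let $X$ be as above and let $\Omega \Subset X$ be admissible. Then the complete K\"ahler-Einstein metric of $\Omega$, normalized by $\Ric(\omega) = -\omega$, is a limit in $C^{\infty}_{\mathrm{loc}}(\Omega)$ of complete cscK metrics on $X$.
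\end{cor}

\noindent For instance, the complex hyperbolic metric of the ball is a limit of complete cscK metrics on $\C^n$. For projective manifolds, removing a divisor takes the place of the blowup in \cite{SD2}, and no stability condition is left:

\begin{cor} \label{Cor affine}
In dimension at least two, every smooth affine variety and every domain of holomorphy admits a complete cscK metric. If $Y$ is a projective manifold of dimension at least two and $D \subset Y$ is any effective ample divisor, then the restriction to $Y \setminus D$ of any K\"ahler class of $Y$ contains a complete cscK metric.
\end{cor}

\noindent We now describe the proof. Write $dd^c = i\partial\bar\partial$, fix a closed real $(1,1)$-form $\chi$ on $X$, and consider the following system for a K\"ahler metric $\omega$ and a function $h$:
\begin{equation} \label{Equation system}
-\Ric(\omega) = \omega + \chi + dd^c h, \qquad \Tr_{\omega}(\chi + dd^c h) = 0.
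\end{equation}
Solutions have scalar curvature $S(\omega) := \Tr_{\omega}\Ric(\omega) = -n$, and $\chi$ determines their class. For $\Omega$ admissible and $g \in C^{\infty}(X)$, let $\cS(\Omega,g)$ be the set of solutions on $\Omega$ such that $\omega$ is uniformly equivalent to $-dd^c\log(-\rho)$ and $h$ extends continuously to $\partial\Omega$ with boundary values $g$. This is a complete, complex version of the second boundary value problem studied in \cite{TW, CW}, and we show that $\cS(\Omega,g)$ is never empty. The difficulty is to keep the solutions from degenerating as $\Omega$ grows, as the K\"ahler-Einstein metrics do on $\C^n$. Our key result is that a suitable choice of boundary data prevents this:

\begin{thm} \label{Thm extension}
Let $X$ be Stein of dimension $n \geq 2$, let $\Omega$ be admissible and let $g \in C^{\infty}(X)$. Given compact sets $K \subset \Omega$ and $Q \subset X$, an integer $m \geq 0$ and $\epsilon_0 > 0$, there are an admissible $\Omega' \supset Q \cup \overline{\Omega}$ and $g' \in C^{\infty}(X)$ such that every metric in $\cS(\Omega',g')$ is within $\epsilon_0$, in $C^m(K)$, of a metric in $\cS(\Omega,g)$.
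\end{thm}

\noindent There are three steps. First we replace $\Omega$ by one of Bishop's special analytic polyhedra $\{|f_1| < 1, \dots, |f_n| < 1\}$. Next we enlarge the polyhedron one variable at a time. Each wall $\{|f_k| = 1\}$ is replaced by many hypersurfaces $\{f_k = a\}$ along which the metric has cusps, and the boundary data are carried outwards by harmonic approximation on the curves where the other $f_j$ are constant. Finally we close the cusps. A divisor $\{P = 0\}$ is filled in by subtracting $2\log(|P|^2 + \epsilon)$ from the data and slightly bending the boundary. The error in $h$ is only $O(\log\log(1/\epsilon))$, and the barrier $\log|P|^2$ removes it in the limit. This last step needs $n \geq 2$, because the level sets of $P$ must reach the boundary.

Our a priori estimates are adapted from Chen-Cheng \cite{CC1}. Theorem \ref{Thm main} follows from Theorem \ref{Thm extension} by an exhaustion argument of the kind used for complete minimal surfaces \cite{Nad}.

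\begin{rem}
\emph{The metrics of Theorem \ref{Thm main} are not unique in general, as Corollary \ref{Cor approx} illustrates. The construction gives no curvature bounds or asymptotics at infinity.}
\end{rem}

\medskip

\section{Proof}

\noindent We begin with notation. Fix a smooth strictly psh exhaustion $r \geq 0$ of $X$ and put $\omega_0 := dd^c r$ and $\kappa := -\Ric(\omega_0)$. Since $X$ is Stein, any class in $H^2(X,\R)$ contains a closed real $(1,1)$-form $\theta$. We fix one and take $\chi := \kappa - \theta$. A \emph{solution} on an open set $U \subset X$ is a smooth pair $(\omega,h)$ satisfying \eqref{Equation system}. For a solution we write $\Delta := \Tr_{\omega}dd^c$ and
$$
F := \log\frac{\omega^n}{\omega_0^n}, \qquad u := F - h, \qquad T := \Tr_{\omega_0}\omega,
$$
so that
$$
\omega = \theta + dd^c u, \qquad \Delta F = n - \Tr_{\omega}\kappa, \qquad \Delta u = n - \Tr_{\omega}\theta.
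$$
Adding a pluriharmonic function to $h$ gives another solution with the same metric. We repeatedly use the arithmetic-geometric mean inequality in the form
\begin{equation} \label{Equation AMGM}
\beta \geq 0, \quad \Tr_{\omega}\beta \leq cn \quad \Longrightarrow \quad \beta^n \leq c^n\omega^n.
\end{equation}
The letters $A, C$ denote large constants and $c$ a small one, which may change from line to line.

\begin{mydef}
A smooth function $q$ is a \emph{subsolution} if $\kappa + dd^c q > 0$ and $(\kappa + dd^c q)^n \geq e^q\omega_0^n$. A function $\psi \in C^{\infty}(X)$ is a \emph{lower} (resp. \emph{upper}) \emph{barrier} on a set if $\chi + dd^c\psi \geq 0$ (resp. $\leq 0$) there.
\end{mydef}

\noindent Thus $\Delta(\psi - h) \geq 0$ for a lower barrier and $\Delta(h - \psi) \geq 0$ for an upper one.

\subsection*{A priori estimates}

\begin{lem} \label{Lemma elementary}
Let $(\omega,h)$ be a solution on $U$.

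\emph{(i)} If $q$ is a subsolution and $F - q$ attains its infimum, then $F \geq q$. In particular, if $U$ lies in a compact set $L$ and $F \to +\infty$ at $\partial U$, then $F \geq -C_L$.

\emph{(ii)} Suppose that $U$ contains a coordinate polydisc with centre $x$ and radii $t_1, \dots, t_n \leq 1$, on which $h \geq -\mu$. Then $u(x) \leq \mu - \sum \log t_j^2 + C$, where $C$ is uniform over any compact family of charts of $X$.
\end{lem}

\begin{proof}
At a minimum of $F - q$ we have $\Tr_{\omega}(\kappa + dd^c q) \leq n$, so $F \geq q$ there by \eqref{Equation AMGM}. For the second assertion take $q = Ar - C$.

For (ii), shrink the radii slightly and write $\theta = dd^c\vartheta$ with $\vartheta$ bounded. Let $\lambda := \sum \log\big(2t_j^2(t_j^2 - |z_j|^2)^{-2}\big)$. The function $u + \vartheta - \lambda$ has an interior maximum, where $e^{u - \mu}\omega_0^n \leq \omega^n \leq (dd^c\lambda)^n \leq Ce^{\lambda}\omega_0^n$. Hence $u \leq \lambda + \mu + C$ on the polydisc.
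\end{proof}

\noindent The next lemma is a weighted form of the $W^{2,p}$ estimate in \cite[Section 3]{CC1}.

\begin{lem} \label{Lemma integral}
Let $\omega_*$ be a K\"ahler metric on $U$ with curvature bounded by $B$, and let $S(\omega) = -n$. Put $F_* := \log(\omega^n/\omega_*^n)$ and $T_* := \Tr_{\omega_*}\omega$. Let $p \geq 2$ and $\alpha \geq p+1$. There is $A = A(n,B,\alpha)$ such that if $dd^c w \geq A\omega_* - A'\omega$ with $A' \geq 0$, then for all $\eta \in C_c^{\infty}(U)$
\begin{align*}
\int \eta^2 T_*^p e^{pw - (p\alpha - 1)F_*}\omega_*^n \leq \; & C\int \eta^2 e^{pw - (p\alpha - p - 1)F_*}\omega_*^n \\
& + C\int |\partial\eta|_*^2\, T_*^{p+n-1}e^{pw - p\alpha F_*}\omega_*^n,
\end{align*}
where $C = C(n,B,p,\alpha,A')$.
\end{lem}

\begin{proof}
Put $\tau := \Tr_{\omega}\omega_*$, $v := e^{w - \alpha F_*}T_*$ and $G := w - (\alpha - 1)F_*$. The Aubin-Yau inequality and the cscK equation give
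$$
\Delta\log T_* \geq \frac{\Delta_*F_*}{T_*} - C_B\tau, \qquad \Delta F_* \leq n + C_B\tau.
$$
Also $\Delta w \geq A\tau - nA'$ and $(\alpha - 1)\Delta_*F_* \geq -A'T_* - \Delta_*G$. With $A := 1 + (1+\alpha)C_B$ we obtain
$$
\tau \leq C_1 + \Delta\log v + \frac{\Delta_*G}{(\alpha - 1)T_*}.
$$
We integrate this against $\eta^2v^p\omega^n$, noting that $v\omega^n/T_* = e^G\omega_*^n$. Let
$$
I := \int\eta^2v^p|\partial\log v|_{\omega}^2\,\omega^n, \qquad I' := \int v^p|\partial\eta|_{\omega}^2\,\omega^n.
$$
Integration by parts gives $\int\eta^2v^p\Delta\log v\,\omega^n \leq -\frac{p}{2}I + \frac{2}{p}I'$. For the last term put $\xi := (p-1)\eta\,\partial\log v + 2\partial\eta$. Since $|\xi|_*^2 \leq T_*|\xi|^2_{\omega}$,
\begin{align*}
\int\eta^2v^{p-1}e^G\Delta_*G\,\omega_*^n &= -\int v^{p-1}e^G\big(\eta^2|\partial G|_*^2 + \eta\,\mathrm{Re}\langle\xi,\partial G\rangle_*\big)\omega_*^n \\
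&\leq \frac14\int v^p|\xi|_{\omega}^2\,\omega^n \leq \frac{(p-1)^2}{2}I + 2I'.
\end{align*}
As $\alpha - 1 \geq p$, it follows that $\int\eta^2v^p(\tau - C_1)\omega^n \leq 2I'$. Therefore
$$
\int\eta^2v^p\omega^n \leq C\int_{\{\tau < 2C_1\}}\eta^2v^p\omega^n + CI'.
$$
To conclude, use $T_* \leq \tau^{n-1}e^{F_*}$ in the first term, and $|\partial\eta|^2_{\omega} \leq T_*^{n-1}e^{-F_*}|\partial\eta|_*^2$ in the second.
\end{proof}

\begin{lem} \label{Lemma tame}
Let $U$ lie in a compact set $L$, and let $d$ be smooth near $\overline{U}$, positive on $U$ and zero on $\partial U$. Suppose that a solution on $U$ has $e^{-nF}/d$ bounded, and that $\int_UT^{p+n-1}e^{-MF}\omega_0^n < \infty$ for some $p \geq 2$ and $M \geq 0$. Then
$$
\int_U T^pe^{-p(p+1+M+2n)F}\omega_0^n \leq C(L,p,M).
$$
\end{lem}

\begin{proof}
By Lemma \ref{Lemma elementary}, $F \geq -C_L$. Apply Lemma \ref{Lemma integral} with $\omega_* = \omega_0$, $w = Ar$ and $\alpha = p + 1 + M + 2n$. Let $\eta$ be a function of $d$, equal to $0$ for $d \leq \delta$ and to $1$ for $d \geq 2\delta$. Then $|\partial\eta|^2 \leq Cd^{-2} \leq Ce^{2nF}$, so the last integral tends to zero with $\delta$ by dominated convergence.
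\end{proof}

\begin{mydef}
A solution on $U \subset L$ is \emph{$L$-tame} if $F \geq -C_L$ and
$$
\int_UT^pe^{-M_pF}\omega_0^n \leq C(L,p,p+n-1) \quad \text{for all } p \geq 2.
$$
Here $M_p := p(2p+3n)$, and the constants are those of Lemmas \ref{Lemma elementary} and \ref{Lemma tame}.
\end{mydef}

\noindent We shall use the interior estimate of Chen-Cheng \cite[Propositions 6.1 and 1.1]{CC1}. It says the following for $p$ large depending on $n$. If $S(\omega) = -n$ on the unit ball of $\C^n$, and $\Tr_{\omega_{\mathrm{euc}}}\omega$ and $\Tr_{\omega}\omega_{\mathrm{euc}}$ are bounded in $L^p$, then on a smaller ball $\omega$ is uniformly equivalent to $\omega_{\mathrm{euc}}$, with bounds on all derivatives. It implies a compactness principle:

\begin{itemize}
\item[(C)] Consider a sequence of solutions, eventually defined on each compact subset of $U$. Suppose that $h$ is locally uniformly bounded, that $F$ is uniformly bounded below, and that for each $p$ there is $M$ such that the integrals $\int T^pe^{-MF}\omega_0^n$ are uniformly bounded. Then a subsequence converges in $C^{\infty}_{\mathrm{loc}}(U)$ to a solution.
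\end{itemize}

\noindent Indeed, $F$ is locally bounded above by Lemma \ref{Lemma elementary}(ii). Hence $T$ and $\Tr_{\omega}\omega_0 \leq T^{n-1}e^{-F}$ are locally bounded in every $L^p$. The derivatives of $h$ are then controlled by Schauder estimates. By Fatou's lemma, limits of $L$-tame solutions are $L$-tame.

\subsection*{The Dirichlet problem at infinity}

Let $\Omega$ be admissible, and put
$$
u_{\Omega} := -(n+1)\log(-\rho) + Ar, \qquad \omega_{\Omega} := \theta + dd^cu_{\Omega},
$$
where $\kappa - t\chi + A\omega_0 \geq \omega_0$ on $\overline{\Omega}$ for all $t \in [0,1]$. By \cite[Section 1]{CY}, the metric $\omega_{\Omega}$ is complete with bounded geometry, $|du_{\Omega}|_{\omega_{\Omega}}$ is bounded, and $\log(\omega_{\Omega}^n/\omega_0^n) - u_{\Omega}$ is smooth on $\overline{\Omega}$. Moreover, $\omega_{\Omega}$ is uniformly equivalent to $-dd^c\log(-\rho)$. For $C$ large and independent of $t \in [0,1]$, the functions
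\begin{equation} \label{Equation subsolution}
-(n+1)\log(t - \rho) + Ar - C
\end{equation}
are subsolutions on $\Omega$.

\begin{prop} \label{Prop Dirichlet}
Let $g \in C^{\infty}(X)$.

\emph{(i)} Let $(\omega,h)$ be a solution on $\Omega$ such that $h - g \to 0$ and $F \to +\infty$ at $\partial\Omega$. If for each $p$ there is $M$ with $\int_{\Omega}T^pe^{-MF}\omega_0^n < \infty$, then $(\omega,h) \in \cS(\Omega,g)$.

\emph{(ii)} Elements of $\cS(\Omega,g)$ satisfy $C^{-1}\omega_{\Omega} \leq \omega \leq C\omega_{\Omega}$, together with bounds on all $\omega_{\Omega}$-covariant derivatives of $\omega$ and $h$. The constants do not depend on the solution. These solutions are $L$-tame for every compact $L \supset \Omega$.

\emph{(iii)} The set $\cS(\Omega,g)$ is not empty.
\end{prop}

\begin{proof}
(i) The barriers $g \pm C\rho$ give $|h - g| \leq C|\rho|$. Lemma \ref{Lemma elementary}(i), applied to \eqref{Equation subsolution} with $t \downarrow 0$, gives $F \geq u_{\Omega} - C$. Each point of $\Omega$ is the centre of a polydisc in $\Omega$ with radii $c|\rho|, c|\rho|^{1/2}, \dots, c|\rho|^{1/2}$. So Lemma \ref{Lemma elementary}(ii) gives $u \leq u_{\Omega} + C$. Thus, with $\omega_* := \omega_{\Omega}$, both $F_*$ and $u - u_{\Omega}$ are bounded in terms of $\Omega$ and $g$.

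For $x \in \Omega$, let $d_x$ be a smoothing of the $\omega_{\Omega}$-distance from $x$, with gradient and Hessian bounded uniformly in $x$. Apply Lemma \ref{Lemma integral} with $\alpha = p+1$ and
$$
w := -A'(u - u_{\Omega}) - Nd_x,
$$
where $A'$ is large depending on $N$. We have $T_* \leq T$, $\omega_{\Omega}^n \leq Ce^F\omega_0^n$ and $F \leq C_x + Cd_x$. So if $N$ is large, depending on the exponent $M$ attached to $p+n-1$, the function $T_*^{p+n-1}e^{-pNd_x}$ is $\omega_{\Omega}^n$-integrable. Letting $\eta \to 1$ with bounded gradient, we get
$$
\int_{\Omega}T_*^pe^{-pNd_x}\omega_{\Omega}^n \leq C\int_{\Omega}e^{-pNd_x}\omega_{\Omega}^n \leq C.
$$
The last bound is uniform in $x$ for large $N$, since volumes grow at most exponentially. The interior estimate of Chen-Cheng now shows that $\omega$ is uniformly equivalent to $\omega_{\Omega}$.

(ii) For elements of $\cS(\Omega,g)$ the function $T_*$ is bounded. So the argument above runs with $N$ depending only on $\Omega$, which gives the uniform estimates. Moreover $e^F$ is comparable to $|\rho|^{-n-1}$, and $T \leq C\rho^{-2} \leq Ce^F$. Lemma \ref{Lemma tame} with $d = -\rho$ and $M = p+n-1$ gives tameness.

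(iii) Let $\mathcal{B}$ be the Cheng-Yau H\"older space $C^{5,1/2}$ of $(\Omega,\omega_{\Omega})$. Put $\omega_t := \kappa - t\chi + dd^cu_{\Omega}$ for $t \in [0,1]$. By \cite[Theorem 4.4]{CY}, for each $h \in \mathcal{B}$ there is a unique $\phi \in C^{7,1/2}$ such that $\omega := \omega_t + dd^c\phi$ is uniformly equivalent to $\omega_{\Omega}$ and
$$
\omega^n = e^{u_{\Omega} + \phi + h}\omega_0^n.
$$
The bounds are uniform for $h$ in bounded sets. Let $\mathcal{T}_t(h)$ be the solution $\tilde h$ of $\Tr_{\omega}(t\chi + dd^c\tilde h) = 0$ with boundary values $tg$. It exists by exhaustion, thanks to the barriers $tg \pm C\rho$, and it satisfies $|\tilde h - tg| \leq C|\rho|$.

By Schauder estimates, $\mathcal{T}$ maps bounded subsets of $[0,1] \times \mathcal{B}$ to bounded subsets of $C^{7,1/2}$. The uniform decay of $\tilde h - tg$ and interpolation show that the images are precompact in $\mathcal{B}$. Continuity of $\mathcal{T}$ then follows from uniqueness of $\phi$ and $\tilde h$. Also $\mathcal{T}_0 = 0$. A fixed point of $\mathcal{T}_t$ is smooth and belongs to the set $\cS(\Omega,tg)$ defined by the form $t\chi$. The estimates in (ii) are uniform in $t$, so the fixed points are bounded in $\mathcal{B}$. The Leray-Schauder theorem \cite[Theorem 11.6]{GT} gives a fixed point of $\mathcal{T}_1$.
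\end{proof}

\subsection*{Punctured polyhedra}

A holomorphic map $f : X \to \C^n$ is \emph{almost proper} if every connected component of the preimage of a compact set is compact. Its fibres are then discrete. We need two theorems of Bishop \cite{Bishop}, for which see also \cite[Chapter VII, Section C]{GR}:
\begin{itemize}
\item[(B1)] If $V$ is a neighbourhood of an $\mathcal{O}(X)$-convex compact set, then there are $f_1, \dots, f_n \in \mathcal{O}(X)$ and a union of components of $\{\max_j |f_j| < 1\}$ which contains the compact set and is relatively compact in $V$.
\item[(B2)] Almost proper maps are dense in $\mathcal{O}(X)^n$.
\end{itemize}

Fix a point $x_0$ and an almost proper map $f$. For $R = (R_1, \dots, R_n)$ with $R_j > |f_j(x_0)|$, let $W = W_R \Subset X$ be the component of $\{|f_j| < R_j \text{ for all } j\}$ containing $x_0$. The map $f$ is proper from $W$ to the polydisc. Put
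$$
\Gamma := \{x \in \overline{W} : |f_j(x)| = R_j \text{ for all } j\}.
$$
By the Oka-Weil theorem, the $\mathcal{O}(X)$-hull of a compact subset of $W$ lies in $W$. The same holds for admissible domains.

Let $Z = (Z_1, \dots, Z_n)$ be finite subsets of the discs $\{|z| < R_j\}$. Enumerate the functions $f_j - a$, $a \in Z_j$, as $P_1, P_2, \dots$, and put
$$
P := \prod_i P_i, \qquad U := W \setminus \{P = 0\}.
$$
We always require \emph{normal crossings}: at each point of $X$, the $P_i$ which vanish there have independent differentials.

Let $e^{\lambda_j}i\,dz \wedge d\bar z$ be the hyperbolic metric of $\{|z| < R_j\} \setminus Z_j$, normalized so that it equals $dd^c\lambda_j$. Put
$$
\Lambda := \sum_j\lambda_j \circ f_j, \qquad J := \Big(\sum_j i\,df_j \wedge d\bar f_j\Big)^n\Big/\omega_0^n.
$$
On $\{J \neq 0\}$ we have $dd^c\log J = -\kappa$, and $\Lambda + \log J$ is a subsolution on $U \cap \{J \neq 0\}$.

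\begin{mydef}
Let $L \supset \overline{W}$ be compact and $g \in C^{\infty}(X)$. We denote by $\cP_L(R,Z,g)$ the set of $L$-tame solutions on $U$ such that
\begin{itemize}
\item[(P1)] $F \geq \Lambda + \log J$;
\item[(P2)] $h \geq \psi$ for each lower barrier $\psi$ on $\overline{W}$ with $\psi \leq g$ on $\Gamma$, and $h \leq \psi$ for each upper barrier $\psi$ on $\overline{W}$ with $\psi \geq g$ on $\Gamma$.
\end{itemize}
\end{mydef}

\noindent The barriers $\pm(Ar - C)$ show that $h$ is bounded in terms of $L$ and $\sup_{\Gamma}|g|$. To verify (P2) we shall use the following maximum principle, which sees only $\Gamma$.

\begin{lem} \label{Lemma MP}
Let $(\omega,h)$ be a solution on $U$ satisfying \emph{(P1)}, with $h$ bounded. Let $\varphi$ be smooth and bounded on $U$, with $\Delta\varphi \geq 0$ and $\limsup_{x \to \xi}\varphi(x) \leq 0$ for all $\xi \in \Gamma$. Then $\varphi \leq 0$.
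\end{lem}

\begin{proof}
Let $b := \log J + \log|P|^2 + Ar + \sum|f_j|^2 - C$. Choose the constants so that, where $JP \neq 0$,
$$
b \leq 0, \qquad dd^cb \geq \omega_0 + \sum_j i\,df_j \wedge d\bar f_j.
$$
If the lemma fails, there are $x_1 \in U$ and $\delta > 0$ with $\varphi + \delta b > 2\delta$ at $x_1$. On the open set $V := \{\varphi + \delta b > \delta\}$ we have $J \geq c$ and $|P| \geq c$. Also $\overline{V} \cap \Gamma = \emptyset$, so $\min_j|f_j|/R_j \leq 1 - c$ on $V$.

Near $\overline{V}$ the $f_j$ are local coordinates. Each point of $V$ is the centre of a polydisc in $U$ with radii $c(R_j - |f_j|)$, and $\lambda_j \circ f_j + 2\log(R_j - |f_j|)$ is bounded on $V$. Hence (P1) and Lemma \ref{Lemma elementary}(ii) give
$$
|F - \Lambda| \leq C \quad \text{on } V.
$$
In particular, $\Lambda - 2F$ is bounded above on $V$ and tends to $-\infty$ at $\partial W$. So for small $\tau > 0$ the function $\varphi + \delta b + \tau(\Lambda - 2F)$ attains its supremum over $V$ at a point of $V$. Taking $\tau$ so small that $\delta\omega_0 + 2\tau\kappa \geq 0$, we get at this point
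$$
\Tr_{\omega}\beta \leq 2n\tau, \qquad \beta := \sum_j\big(\delta + \tau e^{\lambda_j \circ f_j}\big)\,i\,df_j \wedge d\bar f_j.
$$
For at least one $j$ we have $\lambda_j \circ f_j \leq C$ there. So $\beta^n \geq c\tau^{n-1}e^{\Lambda}\omega_0^n \geq c\tau^{n-1}\omega^n$, with $c$ independent of $\tau$. For small $\tau$ this contradicts \eqref{Equation AMGM}.
\end{proof}

\subsection*{Proof of Theorem \ref{Thm extension}}

Enlarging $K$ and $Q$, we may assume that they are connected, that $x_0 \in K$, and that $\overline{\Omega} \subset Q$. Call a metric defined near $K$ \emph{good} if its $C^m(K)$-distance to $\cS(\Omega,g)$ is less than $\epsilon_0$, and \emph{bad} otherwise. A set of solutions is good if all its metrics are. A smooth limit of bad metrics is bad. Write $\mathbf{1} := (1, \dots, 1)$.

\medskip

\noindent \textbf{Step 1: Passing to a polyhedron.}

\begin{lem} \label{Lemma step 1}
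There is an almost proper map $f$ with $K \subset W_{\mathbf{1}} \Subset \Omega$ such that $\cP_L(\mathbf{1},\emptyset,g)$ is good for every compact $L \supset \overline{W}_{\mathbf{1}}$.
\end{lem}

\begin{proof}
By (B1) there is a sequence of maps $f$ whose polyhedra $W = W_{\mathbf{1}} \Subset \Omega$ contain $K$ and eventually contain any compact subset of $\Omega$. By (B2) and a small rescaling, we may assume that each $f$ is almost proper and that $df_j \neq 0$ on $\{|f_j| = 1\}$. Suppose that each of these polyhedra carries a bad solution in $\cP_L(\mathbf{1},\emptyset,g)$, for some $L$ depending on the polyhedron.

We first work on one $W$, and claim that $F \geq q$ for every subsolution $q$ defined near $\overline{W}$. Since $F$ is bounded below, (P1) gives $F - \tau\log J \geq \tau\Lambda - C$ for $0 < \tau < 1$. So $F - q - \tau\log J$ has a minimum in $W \cap \{J \neq 0\}$. There $\Tr_{\omega}(\kappa + dd^cq - \tau\kappa) \leq n$, and so $F \geq q - C\tau$ at that point when $\tau$ is small. Since $J$ is bounded above, the minimum value is at least $-C\tau$. The claim follows as $\tau \to 0$.

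Because $df_j \neq 0$ on $\{|f_j| = 1\}$, the functions
$$
-\frac1n\sum_j\log(1 + t - |f_j|^2) + Ar - C
$$
are subsolutions near $\overline{W}$, with $A, C$ independent of $t \in (0,1]$. Hence $e^{-nF} \leq C\prod(1 - |f_j|^2)$. Now apply Lemma \ref{Lemma tame} with the compact set $\overline{\Omega}$ and $M = M_{p+n-1}$. It gives bounds for $\int_WT^pe^{-M'F}\omega_0^n$, where the bounds and the exponents $M' = M'(p)$ depend on neither $W$ nor $L$.

The claim applied to \eqref{Equation subsolution} with $t = 0$ gives $F \geq u_{\Omega} - C$, and (P2) gives $|h - g| \leq C|\rho|$. These constants are also independent of $W$ and $L$. By (C), a subsequence converges on $\Omega$. The limit is bad, yet it lies in $\cS(\Omega,g)$ by Proposition \ref{Prop Dirichlet}(i). This is a contradiction.
\end{proof}

\noindent Fix this $f$. Choose $R_* > 1$ with $|f_j| < R_*$ on $Q$ for all $j$, and let $L$ be the closure of $W_{R_*\mathbf{1}}$. In what follows $1 \leq R_j \leq R_*$ and each $Z_j$ lies on the unit circle. Thus $K \subset U$ at all times.

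\medskip

\noindent \textbf{Step 2: Moving a wall.} Suppose that $R_k = 1$ and $Z_k = \emptyset$. Let $R'$ be obtained from $R$ by replacing $R_k$ with $R_*$. Write $W' := W_{R'}$ and $f' := (f_j)_{j \neq k}$. As before, $W$, $U$ and $\Gamma$ refer to $R$ and $Z$.

\begin{lem} \label{Lemma leaves}
Let $g_1 \in C^{\infty}(X)$. There are a compact pluripolar set $E \subset \C^{n-1}$ and a constant $C_0$ with the following property. For each $\delta \in (0,1)$ there is $\zeta \in C^{\infty}(X)$ such that

\emph{(i)} $-\delta\omega_0 \leq \chi + dd^c\zeta \leq \delta\omega_0$ on $\ker df'$, at all points of $\overline{W'}$;

\emph{(ii)} $|\zeta - g_1| \leq C_0$ on $\Gamma$, and $|\zeta - g_1| \leq \delta$ on $\Gamma \cap \{\mathrm{dist}(f',E) \geq \delta\}$.
\end{lem}

\begin{proof}
Take a polyhedron $W'' = W_{R''}$ with $R''_j > R'_j$ for all $j$. Let $E$ be the set of critical values of $f'$ on $\overline{W''}$. It is compact. It is contained in a countable union of complex submanifolds of dimension at most $n-2$, so it is pluripolar.

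Each fibre $\{f' = y\}$ is a Stein curve, so its second cohomology vanishes. Hence $\chi$ is exact on the Stein manifold $W'' \cap \{|f' - y| < t\}$ for small $t$, and is of the form $-dd^c\phi_y$ there. Glue finitely many $\phi_y$ by a partition of unity in the variable $y$. The cutoffs are functions of $f'$, so they do not contribute to $dd^c$ on $\ker df'$. We obtain $\zeta_0 \in C^{\infty}(X)$ with $\chi + dd^c\zeta_0 = 0$ on $\ker df'$ over $\overline{W'}$.

Now let $y \notin E$ with $|y_j| = R_j$ for all $j \neq k$. The curve $\Sigma := W'' \cap \{f' = y\}$ is smooth, and $f_k$ maps it properly to a disc. We claim that harmonic functions on $\Sigma$ are dense in the continuous functions on $\gamma := \Sigma \cap \{|f_k| = 1\}$.

It suffices to approximate a smooth function $G$ on $\Sigma$ that is locally constant near the critical points of $f_k$. Then $\pm dd^cG \leq Cdd^c|f_k|^2$ on $\{|f_k| \leq R_*\}$. For $t > 1$ close to $1$, let $G_t$ be harmonic on $\{|f_k| < t\}$ with boundary values $G$. The maximum principle gives $|G_t - G| \leq C(t^2 - |f_k|^2)$, so $G_t \to G$ on $\gamma$ as $t \downarrow 1$. The complement of $\{|f_k| \leq 1\}$ in $\Sigma$ has no relatively compact component. So by the harmonic Runge theorem \cite{Malgrange}, $G_t$ is a uniform limit on this set of harmonic functions on $\Sigma$. This proves the claim.

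We can thus find $\zeta_y \in C^{\infty}(X)$, harmonic on $\Sigma$ near $\overline{W'}$, with $|\zeta_y - (g_1 - \zeta_0)| < \delta$ on $\gamma$. By continuity, the same inequality holds at points of $\Gamma$ where $f'$ is close to $y$. Likewise $\pm dd^c\zeta_y \leq \delta\omega_0$ on $\ker df'$ at points of $\overline{W'}$ where $f'$ is close to $y$. Choose finitely many such points $y_a$, and cutoffs $\eta_a \geq 0$ supported in the corresponding neighbourhoods. Arrange that $\sum\eta_a \leq 1$, with equality at all $y$ satisfying $|y_j| = R_j$ and $\mathrm{dist}(y,E) \geq \delta$. Then
$$
\zeta := \zeta_0 + \sum_a(\eta_a \circ f')\,\zeta_{y_a}
$$
has the required properties, with $C_0 := 1 + \sup_{\Gamma}|g_1 - \zeta_0|$.
\end{proof}

\begin{lem} \label{Lemma step 2}
If $\cP_L(R,Z,g_1)$ is good, then $\cP_L(R',Z',g_2)$ is good for some $g_2 \in C^{\infty}(X)$ and some $Z'$ which differs from $Z$ only in the $k$-th entry.
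\end{lem}

\begin{proof}
Suppose not. Fix $\delta$ and take $g_2 = \zeta$ from Lemma \ref{Lemma leaves}. Put $\sigma := \sum_{j \neq k}(R_j^2 - |f_j|^2)$, which vanishes on $\Gamma$ and on the corresponding set $\Gamma' \subset \overline{W'}$. By Lemma \ref{Lemma leaves}(i) and compactness, for $A_{\delta}$ large the functions
$$
\zeta \mp \Big(2\delta\big(\max_Lr - r\big) + A_{\delta}\sigma\Big)
$$
are a lower and an upper barrier on $\overline{W'}$. So every element of $\cP_L(R',Z',\zeta)$ satisfies
\begin{equation} \label{Equation transport}
|h - \zeta| \leq C\delta + A_{\delta}\sigma,
\end{equation}
whatever $Z_k'$ is, with $C$ independent of $\delta$.

Let $Z_k'$ run through a sequence of finite subsets of the unit circle which become dense in it. The normal crossing condition can be kept, since each new point need only avoid the countably many critical values of $f_k$ on the strata of $\{P = 0\}$ and on $X$. Choose a bad solution for each $Z_k'$. By (C) and \eqref{Equation transport}, a subsequence converges on $U$ to a bad $L$-tame solution $(\omega_{\delta},h_{\delta})$.

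This limit satisfies (P1). Indeed, fix $|z| < 1$ and consider universal covering maps from the unit disc to $\{|\cdot| < R_*\} \setminus Z_k'$ which send $0$ to $z$. They are uniformly bounded. By Hurwitz's theorem, any non-constant limit omits the unit circle, so it maps into the unit disc. By the Schwarz lemma, the lower limit of the hyperbolic densities at $z$ is at least the density of the unit disc.

By \eqref{Equation transport} and Lemma \ref{Lemma MP}, we have $h_{\delta} \geq \psi - C\delta$ for every lower barrier $\psi$ on $\overline{W}$ with $\psi \leq \zeta$ on $\Gamma$. The symmetric statement holds for upper barriers. By Lemma \ref{Lemma leaves}(ii), the $h_{\delta}$ are therefore uniformly bounded. Using (C) again as $\delta \to 0$, we obtain a bad $L$-tame solution $(\omega,h)$ on $U$ satisfying (P1). To reach a contradiction it remains to check (P2) for $g_1$.

By Josefson's theorem \cite{Josefson}, there is a psh function $v \not\equiv -\infty$ on $\C^{n-1}$ with $v = -\infty$ on $E$. Let $v_i \downarrow v$ be smooth and psh, normalized so that $v_i \leq 0$ on $f'(L)$. Let $\psi$ be a lower barrier with $\psi \leq g_1$ on $\Gamma$, and fix $\tau > 0$. For $i$ large, $\tau v_i < -C_0$ on a neighbourhood of $E$. For small $\delta$, the lower barrier $\psi + \tau v_i \circ f' - \delta$ is then at most $\zeta$ on $\Gamma$. Hence $h \geq \psi + \tau v \circ f'$. Since $v \circ f'$ is finite almost everywhere, letting $\tau \to 0$ gives $h \geq \psi$. Upper barriers are treated in the same way.
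\end{proof}

\noindent Starting from Lemma \ref{Lemma step 1} and applying Lemma \ref{Lemma step 2} for $k = 1, \dots, n$, we find $Z$ and $g_* \in C^{\infty}(X)$ such that $\cP_L(R_*\mathbf{1},Z,g_*)$ is good. From now on $W := W_{R_*\mathbf{1}}$, which contains $Q$.

\medskip

\noindent \textbf{Step 3: Closing the cusps.} Multiply the $P_i$ by constants so that $|P_i| \leq 1/2$ on $L$. Let $Q_1$ be a connected compact set with $Q \subset Q_1 \subset W$. By \cite[Theorem 5.1.6]{Hormander}, there is a smooth strictly psh exhaustion $\varrho$ of $X$ with $\varrho < 0$ on $Q_1$ and $\{\varrho \leq 1\} \subset W$. For small $\epsilon > 0$ put
$$
\ell := \log(1/\epsilon), \qquad \delta := \ell^{-2}, \qquad s := \log(|P|^2 + \epsilon), \qquad \varrho_{\epsilon} := \varrho + \delta s - t_{\epsilon},
$$
where $t_{\epsilon} \in (0,\delta)$ is chosen so that $0$ is a regular value of $\varrho_{\epsilon}$. The function $s$ is psh, with $s \geq -\ell$ on $X$ and $s \leq 0$ on $L$. So the component $\Omega_{\epsilon}$ of $\{\varrho_{\epsilon} < 0\}$ containing $Q_1$ is admissible and lies in $\{\varrho \leq 1\}$.

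\begin{lem} \label{Lemma cusp}
There is $C$, independent of small $\epsilon$, such that every element of $\cS(\Omega_{\epsilon}, g_* - 2s)$ satisfies
$$
h \geq -2s - C\log\ell, \qquad F \geq -s - C\log\ell.
$$
\end{lem}

\begin{proof}
All constants below are independent of $\epsilon$. The function $g_* - 2s + A(\max_Lr - r)$ is an upper barrier. For small $\epsilon$, the function $g_* - 2s + 2\varrho_{\epsilon}/\delta$ is a lower barrier, since its $dd^c$ equals $dd^cg_* + 2\delta^{-1}dd^c\varrho$. Hence
\begin{equation} \label{Equation collar}
h \leq -2s + C \ \text{ on } \Omega_{\epsilon}, \qquad h \geq -2s - C \ \text{ on } \Omega_{\epsilon} \cap \{\varrho_{\epsilon} \geq -\delta\}.
\end{equation}

\emph{An upper bound for $u$.} Let $x \in \Omega_{\epsilon}$ with $\varrho_{\epsilon}(x) = -\delta/2$. By the normal crossing condition, $L$ is covered by finitely many charts in which $P$ is a unit times $z_1 \cdots z_l$, for some $0 \leq l \leq n$, and $|z_j| \leq 1$. In such a chart choose $t_j \in (0,1]$ with $t_j \geq |z_j(x)|$ for $j \leq l$ and $t_j = 1$ for $j > l$, so that
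$$
t_1^2 \cdots t_n^2 = \max\big(|z_1 \cdots z_l|^2(x),\epsilon\big).
$$
This product is comparable to $e^{s(x)}$. On the polydisc with centre $x$ and radii $c\delta t_j$ we have $|P - P(x)| \leq Cc\delta e^{s(x)/2}$. So $s$ and $\varrho$ vary by at most $Cc\delta$ there. For $c$ small the polydisc therefore lies in $\{-\delta < \varrho_{\epsilon} < 0\}$. By \eqref{Equation collar} and Lemma \ref{Lemma elementary}(ii),
$$
u(x) \leq 2s(x) - \log\big(\delta^{2n}e^{s(x)}\big) + C \leq s(x) + C\log\ell.
$$
Now $u + Ar$ is strictly psh, and $s$ is constant on the level sets of $P$. Since $n \geq 2$, these level sets have positive dimension at each point. The maximum principle on them gives
\begin{equation} \label{Equation u upper}
u \leq s + C\log\ell \quad \text{on } \Omega_{\epsilon} \cap \{\varrho_{\epsilon} \leq -\delta/2\}.
\end{equation}

\emph{A lower bound for $u$.} Let $s_i := \log(1 + |P_i|^2/\epsilon)$, so that $0 \leq s_i \leq \ell$ on $L$. A direct computation gives
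$$
dd^c\big(s_i + \tfrac12s_i^2\big) \geq dd^cs_i + i\,\partial s_i \wedge \bar\partial s_i = \frac{i\,dP_i \wedge d\bar P_i}{|P_i|^2 + \epsilon}.
$$
Put $\underline{u} := s + Ar + \ell^{-2}\sum(s_i + \frac12s_i^2)$. Then $|\underline{u} - s| \leq C$ on $L$. For $A$ large, both $\theta + dd^c\underline{u}$ and $\kappa + 2\theta + dd^c\underline{u}$ dominate
$$
\beta := \omega_0 + \ell^{-2}\sum_i\frac{i\,dP_i \wedge d\bar P_i}{|P_i|^2 + \epsilon}.
$$
The normal crossing condition and the inequality $\prod(|P_i|^2 + \epsilon) \leq Ce^s$ give
\begin{equation} \label{Equation beta}
\beta^n \geq c\,\ell^{-2n}e^{-s}\omega_0^n.
\end{equation}
Since $u \to +\infty$ at $\partial\Omega_{\epsilon}$, the function $u - \underline{u}$ has a minimum, where $\omega \geq \beta$. At that point $u + h = F \geq -s - C\log\ell$, so $u \geq s - C\log\ell$ by \eqref{Equation collar}. Thus
\begin{equation} \label{Equation u lower}
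u \geq s - C\log\ell \quad \text{on } \Omega_{\epsilon}.
\end{equation}

\emph{A lower bound for $h$.} We adapt the argument of \cite{HZ} and \cite[Proposition 2.1]{CC1}. The function $F + 2u - \underline{u}$ also has a minimum, where
$$
0 \leq \Delta(F + 2u - \underline{u}) \leq 3n - \Tr_{\omega}\beta.
$$
By \eqref{Equation AMGM} and \eqref{Equation beta}, $F \geq -s - C\log\ell$ at that point. By \eqref{Equation u lower}, the minimum value is then at least $-C\log\ell$. So $F + 2u \geq s - C\log\ell$ on $\Omega_{\epsilon}$. Where $\varrho_{\epsilon} \leq -\delta/2$, it follows from \eqref{Equation u upper} that
$$
h = (F + 2u) - 3u \geq -2s - C\log\ell.
$$
On the rest of $\Omega_{\epsilon}$ this inequality is contained in \eqref{Equation collar}. Adding \eqref{Equation u lower} gives the bound for $F$.
\end{proof}

\noindent We can now finish the proof of Theorem \ref{Thm extension}. It suffices to show that one of the sets $\cS(\Omega_{\epsilon}, g_* - 2s)$ is good. Suppose that each of them contains a bad solution. We first fix $Q_1$ and let $\epsilon \to 0$.

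Off $\{P = 0\}$, replace $h$ by $\tilde h := h + 2\log|P|^2$. This gives an $L$-tame solution with the same metric. Consider
$$
\Omega_{\epsilon}^* := \Omega_{\epsilon} \cap \{|P|^2 > \sqrt{\epsilon}\},
$$
on which $0 \leq s - \log|P|^2 \leq \sqrt{\epsilon}$. On the part of its boundary inside $\Omega_{\epsilon}$ we have $\log|P|^2 = -\ell/2$.

Let $\psi$ be an upper barrier with $\psi \geq g_*$ on $\overline{W}$. Then $h \leq \psi - 2s$, so $\tilde h \leq \psi$. Next let $\psi$ be a lower barrier with $\psi \leq g_*$ on $\overline{W}$. On the inner boundary of $\Omega_{\epsilon}^*$ we have $\tilde h \geq -C\log\ell$ by Lemma \ref{Lemma cusp}. On the outer boundary we have $\tilde h \geq g_* - 2\sqrt{\epsilon}$. The maximum principle gives
$$
\tilde h \geq \psi - 2\sqrt{\epsilon} + C\,\frac{\log\ell}{\ell}\log|P|^2 \quad \text{on } \Omega_{\epsilon}^*.
$$
The error terms tend to zero locally uniformly off $\{P = 0\}$.

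For (P1), fix $\tau \in (0,1)$ and consider $q := \Lambda + \log J + \tau\log|P|^2$. It is a subsolution on $U \cap \{J \neq 0\}$. On the compact set $\{\varrho \leq 1\}$ we have $\Lambda \leq -\log|P|^2 + C$. So Lemma \ref{Lemma cusp} gives
$$
F - q \geq \tfrac12\tau\ell - C\log\ell > 0
$$
on the inner boundary of $\Omega_{\epsilon}^*$, for small $\epsilon$. Moreover $F - q \to +\infty$ at the outer boundary and along $\{J = 0\}$. If $F - q$ were negative somewhere, it would therefore attain its infimum, contrary to Lemma \ref{Lemma elementary}(i). Hence $F \geq q$ on $\Omega_{\epsilon}^*$.

By (C) we may pass to a limit as $\epsilon \to 0$, and then let $\tau \to 0$. We get a bad $L$-tame solution on $\mathrm{int}(Q_1) \setminus \{P = 0\}$ satisfying (P1) and
\begin{equation} \label{Equation weak barrier}
\psi_- \leq \tilde h \leq \psi_+
\end{equation}
for all lower and upper barriers $\psi_-, \psi_+$ with $\psi_- \leq g_* \leq \psi_+$ on $\overline{W}$. Now let $Q_1$ exhaust $W$ and apply (C) once more. This gives a bad solution on $U$ with the same properties. In particular $\tilde h$ is bounded.

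Finally we check that $\tilde h$ has boundary values $g_*$ on $\Gamma$. Let $\xi \in \Gamma$ and $\tau > 0$. The pluriharmonic function
$$
\phi := \mathrm{Re}\sum_j\overline{f_j(\xi)}f_j - nR_*^2
$$
is non-positive on $\overline{W}$, and vanishes there only on the finite set $\overline{W} \cap f^{-1}(f(\xi))$. Choose $G \in \mathcal{O}(X)$ such that the lower barrier $Ar + \mathrm{Re}\,G$ equals $g_* - \tau$ on this finite set. For $N$ large, $\psi_- := Ar + \mathrm{Re}\,G + N\phi$ is at most $g_*$ on $\overline{W}$. So \eqref{Equation weak barrier} gives $\liminf_{x \to \xi}\tilde h \geq g_*(\xi) - \tau$. The upper bound is symmetric, and thus $\tilde h \to g_*(\xi)$ at $\xi$.

Lemma \ref{Lemma MP} now gives (P2). We have produced a bad element of $\cP_L(R_*\mathbf{1},Z,g_*)$, which contradicts Step 2. This proves Theorem \ref{Thm extension}. \qed

\subsection*{Proof of Theorem \ref{Thm main}}

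Start with any admissible $\Omega_1 \ni x_0$ and any $g_1 \in C^{\infty}(X)$. We construct $(\Omega_j,g_j)$ inductively and write $\cS_j := \cS(\Omega_j,g_j)$.

By Proposition \ref{Prop Dirichlet}(ii), there is a complete metric $\hat\omega_j$ on $\Omega_j$ such that $\omega \geq 2\hat\omega_j$ for all metrics $\omega$ in $\cS_j$. Choose a compact set $K_j \subset \Omega_j$ containing the closed $\hat\omega_j$-ball of radius $j$ about $x_0$, and also $\overline{\Omega}_{j-1}$ if $j > 1$. Choose $\epsilon_j > 0$, at most $\epsilon_{j-1}/2$ if $j > 1$, so small that any form within $2\epsilon_j$ of $\cS_j$ in $C^0(K_j)$ dominates $\hat\omega_j$ on $K_j$. Theorem \ref{Thm extension} provides $(\Omega_{j+1},g_{j+1})$ such that $\Omega_{j+1} \supset \overline{\Omega}_j \cup \{r \leq j\}$ and every metric in $\cS_{j+1}$ is within $\epsilon_j$ of $\cS_j$ in $C^j(K_j)$.

By Proposition \ref{Prop Dirichlet}(iii) we can pick a metric $\omega_i$ in each $\cS_i$. For $i > j$ it is within $2\epsilon_j$ of $\cS_j$ in $C^j(K_j)$, and $\cS_j$ is bounded in this norm. So a subsequence of the $\omega_i$ converges in $C^{\infty}_{\mathrm{loc}}(X)$ to a closed form $\omega$, with $\omega \geq \hat\omega_j$ on $K_j$ for every $j$. Thus $\omega$ is a K\"ahler metric and $S(\omega) = -n$.

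The open $\omega$-ball of radius $j$ about $x_0$ lies in $K_j$, so $\omega$ is complete. Each $\omega_i - \theta$ is exact on $\Omega_i$, so $\omega$ and $\theta$ have the same periods on all $2$-cycles of $X$. Hence $[\omega] = [\theta]$, as required. \qed

\medskip

\subsection{Proof of Corollary \ref{Cor approx} and Corollary \ref{Cor affine}}

For Corollary \ref{Cor approx}, take $\theta = \kappa$, so that $\chi = 0$. Run the construction above from $\Omega_1 = \Omega$ and $g_1 = 0$. By the maximum principle, $h = 0$ for every element of $\cS(\Omega,0)$. This set therefore consists of the complete K\"ahler-Einstein metric of $\Omega$, which is unique by \cite{CY}. We may take $K_1$ arbitrarily large and $\epsilon_1$ arbitrarily small, and we may use $C^{m+j}$ in place of $C^j$ for any fixed $m$. The resulting complete cscK metric on $X$ is within $2\epsilon_1$ of the K\"ahler-Einstein metric in $C^m(K_1)$, which proves the corollary.

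Smooth affine varieties and domains of holomorphy are Stein, and the complement of an effective ample divisor in a projective manifold is affine. Corollary \ref{Cor affine} is thus a special case of Theorem \ref{Thm main}. \qed

\medskip

\end{document}
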